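\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{open}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\BW}{\operatorname{BW}}

\title[Desingularizing representatives of $\mathbb{Z}_2$-homology classes]{Desingularizing nonorientable spanning surfaces and representatives of $\mathbb{Z}_2$-homology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gabai's theorem that singular surfaces in a 3-manifold are no more efficient than embedded ones fails for nonorientable surfaces. We prove that, up to a universal constant factor, the failure is confined to solid tori and thickened tori. Every singular surface representing a $\Z_2$-homology class in a closed orientable 3-manifold, or spanning a knot, can be replaced by one of comparable genus whose singularities lie in disjoint copies of two simple models. In the hyperbolic case we measure the failure. The minimal embedded genus of a class, and the crosscap number of a knot, are comparable to their immersed versions plus an explicit sum of Bredon--Wood numbers over short geodesics. We also answer a question of Hughes and Kim by finding slice knots with arbitrarily large immersed crosscap number.
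\end{abstract}

\maketitle

\section{Introduction}

The complexity of a class in the second homology of a 3-manifold can be measured by the surfaces which represent it, and one may either insist that these be embedded or allow them to be singular. For integral classes and oriented surfaces, Gabai \cite{Gabai} proved that the choice makes no difference. In particular, the Seifert genus of a knot cannot be lowered by letting a Seifert surface cross itself away from the knot.

Hughes and Kim \cite{HK} showed that nonorientable surfaces behave differently. A simple closed curve on the boundary of a solid torus which winds around it a nonzero even number of times bounds an immersed M\"obius band, swept out by diameters of meridian disks. We call this the \emph{standard M\"obius band}. They proved that the knots whose immersed crosscap number $\gamma_I$ equals 1 are the nontrivial $(2p,q)$-torus and $(2p,q)$-cable knots, all of which bound such a band, although their crosscap numbers $\gamma_3$ are unbounded. They also found $\Z_2$-homology classes which are represented by an immersed $\mathbb{RP}^2$ but only by embedded surfaces of large genus. This leaves open what remains of Gabai's theorem in the nonorientable setting. Our main result is that it holds up to a constant factor, once the standard M\"obius band and one close relative are allowed.

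For a compact surface $F$ we write $b(F)=\dim H_1(F;\Z_2)$. A properly immersed surface $G$ in a 3-manifold $Y$ is \emph{toral} if there is a disjoint union $U\subset \operatorname{int} Y$ of solid tori and thickened tori $T^2\times I$, with boundary transverse to $G$, such that
\begin{itemize}
\item all self-intersections of $G$ lie in the interior of $U$,
\item the part of $G$ in each solid torus is a standard M\"obius band, and
\item the part of $G$ in each thickened torus is a twice-punctured projective plane, with one boundary curve on each side.
\end{itemize}
Note that $U$ has at most $b(G)$ components.

\begin{thm}
\label{thm:main}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item Let $Y$ be a closed orientable 3-manifold. If $\alpha\in H_2(Y;\Z_2)$ is represented by a continuous map from a closed surface $F$, then it is represented by a toral surface $G$ with $b(G)\leq C\,b(F)$.
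\item The exterior of every nontrivial knot $K$ contains a connected nonorientable toral surface $G$, bounded by a longitude, with $b(G)\leq C\,\gamma_I(K)$.
\end{enumerate}
\end{thm}

For hyperbolic manifolds we can say what it costs to remove the remaining singularities. Let $h(\alpha)$ and $h_I(\alpha)$ be the least values of $b(F)$ among closed embedded and closed immersed surfaces representing $\alpha$. Let $\area(\alpha)$ be the infimal area of a smooth map of a closed surface representing $\alpha$.

Suppose that $p$ is even and coprime to $q$. Let $N(p,q)$ be the least value of $b$ for an embedded surface in a solid torus whose boundary is a single curve running $p$ times longitudinally and $q$ times meridionally. These numbers were computed by Bredon and Wood \cite{BW} by a continued fraction algorithm; for example $N(2k,1)=k$. Given a closed geodesic $c$ of complex length $z$, choose $p$ even and $q$ odd minimizing $|pz+2\pi i q|$, and put $N(c)=N(p,q)$. The pair $(p,q)$ is the twisting parameter of Davies, Juh\'asz, Lackenby and Toma\v{s}ev \cite{DJLT}. We fix a small universal constant $\ell_0$ in Section~\ref{sec:hyperbolic}, and set
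\[
\BW(\alpha)=\sum_c N(c),
\]
where $c$ runs over the unoriented primitive closed geodesics of length less than $\ell_0$ which have odd intersection number with $\alpha$. For a hyperbolic knot $K$ we define $\BW(K)$ in the same way, using the geodesics which have odd linking number with $K$. Throughout the paper, the constants implied by $O(\cdot)$ and $\asymp$ are universal.

\begin{thm}
\label{thm:formula}
If $Y$ is a closed orientable hyperbolic 3-manifold and $\alpha\in H_2(Y;\Z_2)$ is nonzero, then
\[
h_I(\alpha)\asymp \area(\alpha)\qquad\text{and}\qquad h(\alpha)\asymp h_I(\alpha)+\BW(\alpha).
\]
If $K$ is a hyperbolic knot, then $\gamma_3(K)\asymp \gamma_I(K)+\BW(K)$.
\end{thm}

Thus the minimal embedded genus of a class in a closed hyperbolic 3-manifold can be read, up to a bounded factor, from its area and from the complex lengths of the short geodesics. The proof also gives the following bounds, in which $\ell$ is the length of a shortest closed geodesic.

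\begin{cor}
\label{cor:systole}
In the setting of Theorem~\ref{thm:formula},
\begin{align*}
h_I(\alpha)&=O(\vol Y), & h(\alpha)&=O\big((1+\ell^{-1/2})\,h_I(\alpha)\big),\\
\gamma_I(K)&=O(\vol (S^3\backslash K)), & \gamma_3(K)&=O\big((1+\ell^{-1/2})\,\gamma_I(K)\big).
\end{align*}
The exponent $1/2$ in the bound for $h(\alpha)$ cannot be lowered.
\end{cor}

Hughes and Kim asked whether $\gamma_I-\gamma_4$ is unbounded above, where $\gamma_4$ is the 4-dimensional crosscap number. One step in the proof of Theorem~\ref{thm:main} shows that it is.

\begin{cor}
\label{cor:slice}
There are slice knots with arbitrarily large immersed crosscap number.
\end{cor}

The closest earlier work is as follows. Du and Zhao \cite{DZ} study immersed representatives of least genus in closed geometric 3-manifolds which are not hyperbolic, and Du and Wang \cite{DW} study embedded representatives in Sol manifolds. In \cite{DJLT} a hyperbolic knot is shown to have a spanning surface, of prescribed slope, whose complexity is at most a constant times the volume divided by the cube of the injectivity radius. For the crosscap number, Corollary~\ref{cor:systole} lowers that exponent from $3$ to $1/2$ and replaces the volume by $\gamma_I$. We borrow from \cite{DJLT} the use of Voronoi cells to build unoriented surfaces, and the idea of correcting by short geodesics of odd linking number. For real coefficients, least area is compared with the Thurston norm in \cite{BSV,BD}. We have not tried to compute the constants in our theorems, but Proposition~\ref{prop:explicit} gives an explicit bound in terms of the injectivity radius.

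\section{Toral surfaces}
\label{sec:toral}

\subsection{Conventions}
Homology and cohomology have $\Z_2$ coefficients unless stated otherwise, and all 3-manifolds are orientable. Surfaces are compact, and may be disconnected or nonorientable. A \emph{singular surface} in $Y$ is a map $(F,\partial F)\to(Y,\partial Y)$. Recall that $\gamma_I(K)$ is the least value of $b$ for a connected nonorientable immersed surface in the exterior $E(K)$ which is embedded near its boundary and is bounded by a longitude \cite{HK}. Such a surface represents the nonzero class of $H_2(E(K),\partial E(K))$.

The \emph{size} $|F|$ of a surface is $b(F)$ plus its number of components. A surface $F$ has at most $|F|$ boundary curves, and has a triangulation with $O(|F|)$ triangles. To \emph{surger} $F$ along a two-sided simple closed curve is to cut it there and cap off with two disks. This does not increase $b(F)$.

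Suppose that $G$ is properly embedded in a 3-manifold whose boundary consists of tori, and is dual to a cohomology class $\omega$. On each boundary torus $T$, cap off the inessential curves of $\partial G$ by disks, join adjacent essential curves in pairs by annuli, and push these additions into the interior. We call this \emph{tidying} $G$. The result is still dual to $\omega$ and has size $O(|G|)$. It misses $T$ if $\omega|_T=0$. Otherwise it meets $T$ in just one of the original essential curves, and this curve is dual to $\omega|_T$.

\subsection{Surfaces in solid tori and thickened tori}
We write $\Delta(s,t)$ for the geometric intersection number of two slopes on a torus $T$. The first part of the next lemma goes back to \cite{BW}.

\begin{lem}
\label{lem:slopes}
Let $s$ and $t$ be slopes on $T$.
\begin{enumerate}
\item There is a slope $s'$, congruent to $s$ modulo 2 and with $\Delta(s',t)\leq 1$, such that $s\times 0$ and $s'\times 1$ cobound an embedded annulus with at most $\Delta(s,t)/2$ crosscaps in $T\times I$.
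\item If $s$ and $t$ are congruent modulo 2, then $s\times 0$ and $t\times 1$ cobound an immersed twice-punctured projective plane in $T\times I$ which is embedded near its boundary.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), suppose that $s\cdot t=n\geq 2$. Complete $s$ to a basis $s,v$ of $H_1(T;\Z)$. Then $v\cdot t$ is coprime to $n$, so after adding a multiple of $s$ to $v$ we have $0<v\cdot t<n$. The slope $s-2v$ satisfies $\Delta(s-2v,t)\leq n-2$. It is obtained from $s$ by one nonorientable band move, which traces out an embedded annulus with one crosscap. Now use induction on $n$.

For (2), the class $s-t$ is divisible by 2 in $\pi_1(T)$, so there is a map of a twice-punctured projective plane $P$ with the required boundary. Make it generic, and an embedding near $\partial P$. Its pinch points are the ends of its double arcs, so there is an even number of them. Their number modulo 2 is the obstruction in $H^2(P,\partial P;\pi_1(V_{3,2}))\cong\Z_2$ to extending the differential from a collar of $\partial P$ to an injective bundle map. By Hirsch's theorem \cite{Hirsch}, the map can therefore be approximated by an immersion, relative to a collar.
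\end{proof}

If $s=(p,q)$ is a slope on the boundary of a solid torus with even winding number $p$, we write $N(s)=N(p,q)$. Any two such slopes are congruent modulo 2, so Lemma~\ref{lem:slopes}(1) gives
\begin{equation}
\label{eq:N}
|N(s)-N(t)|\leq \tfrac12\Delta(s,t)\qquad\text{and}\qquad N(s)\leq \tfrac12|p|.
\end{equation}

The next lemma reduces Theorem~\ref{thm:main} to a problem about embedded surfaces.

\begin{lem}
\label{lem:complete}
Let $Y$ be a compact 3-manifold with empty or toral boundary, and let $\alpha\in H_2(Y,\partial Y)$. Let $U\subset\operatorname{int}Y$ be a disjoint union of $k$ solid tori and thickened tori. Suppose that a properly embedded surface $G_0\subset Y\backslash \operatorname{int}U$ represents the image of $\alpha$ in $H_2(Y,U\cup\partial Y)$. Then $\alpha$ is represented by a toral surface of size $O(|G_0|+k)$. If $Y=E(K)$ and $\alpha\neq0$, this surface can be taken to be connected, nonorientable and bounded by a longitude.
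\end{lem}

\begin{proof}
Let $\omega\in H^1(Y)$ be dual to $\alpha$, and tidy $G_0$. Suppose that it meets a solid torus of $U$. Since $\omega$ vanishes on the meridian, the curve of intersection has even winding number, and we fill it with a meridian disk or a standard M\"obius band. Suppose that it meets a thickened torus. Since $\omega$ has the same restriction to both sides, there is one curve on each side and the two are congruent modulo 2. We join them using Lemma~\ref{lem:slopes}(2).

The class of the resulting surface differs from $\alpha$ by an element of the image of $H_2(U)$, that is, by a sum of core tori $T$ of thickened tori. If the surface misses such a thickened torus, we add $T$ as a new component. Otherwise it contains an embedded collar $s\times[0,\eta]$ there. We replace this by the track of $s$ under a loop of translations of $T$ which crosses $s$ once, and this adds $[T]$ to the class. Finally we delete from $U$ the components which received no M\"obius band or projective plane.

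If $Y=E(K)$, the boundary is now one curve congruent to the Seifert longitude modulo 2. We change it to that longitude by applying Lemma~\ref{lem:slopes}(2) in a further thickened torus, and discard closed components, which are null-homologous.
\end{proof}

\section{Surfaces in geometric pieces}
\label{sec:pieces}

In this section we carry out the construction in a single piece of the JSJ decomposition. A piece may have many boundary tori which the given surface never approaches, and we cannot afford to use all of them. For this reason we keep track of homology relative to only part of the boundary.

\begin{prop}
\label{prop:piece}
Let $M$ be a compact connected 3-manifold which is Seifert fibered, or whose interior is hyperbolic of finite volume. Let $f:F\to M$ be a singular surface of size $m\geq1$. Then there are
\begin{itemize}
\item a union $V$ of $O(m)$ disjoint solid tori in the interior of $M$,
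\item a union $A$ of $O(m)$ boundary tori, containing $f(\partial F)$, and
\item a properly embedded surface $G\subset M\backslash\operatorname{int}V$ of size $O(m)$, with boundary in $\partial V\cup A$,
\end{itemize}
such that $[G]=f_*[F]$ in $H_2(M,V\cup A)$.
\end{prop}

\subsection{Seifert fibered pieces}

\begin{proof}[Proof of Proposition~\ref{prop:piece} when $M$ is Seifert fibered]
Let $A$ be the union of the boundary tori which meet $f(\partial F)$, and let $\omega\in H^1(M,\partial M\backslash A)$ be dual to $f_*[F]\in H_2(M,A)$. Let $\mathcal O$ be the base orbifold. We say that $\mathcal O$ is \emph{small} if its genus, its number of boundary circles and its number of cone points are all $O(m)$. We claim that either $\mathcal O$ is small, or else $\omega$ vanishes on the regular fiber and on all but at most $m$ exceptional fibers.

If $\mathcal O$ is not hyperbolic then it is small, so suppose that it is hyperbolic. For a component $F'$ of $F$, let $\Lambda$ be the image of $\pi_1(F')$ in $\pi_1^{\rm orb}(\mathcal O)$. This group has rank at most $b(F')$. Let $\mathcal O'\to\mathcal O$ be the corresponding cover. Then $f|_{F'}$ lifts to the induced cover $M'$ of $M$, which is Seifert fibered over $\mathcal O'$.

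Suppose that $\mathcal O'$ is compact. A torsion-free subgroup of finite index $n$ in $\Lambda$ has rank at least $1+n|\chi(\mathcal O')|$, and by Schreier's formula it has rank at most $1+n(b(F')-1)$. Hence $|\chi(\mathcal O)|\leq|\chi(\mathcal O')|\leq m$, and $\mathcal O$ is small.

Suppose instead that $\mathcal O'$ is noncompact. Then $\Lambda$ is a free product of cyclic groups, with one finite factor for each cone point. By Grushko's theorem $\mathcal O'$ has at most $b(F')$ cone points. The regular fibers of $M'$ are all isotopic, and some of them miss the lift of $F'$, so all of them have intersection number zero with it. It follows that $F'$ has intersection number zero with the regular fiber of $M$, and with all but at most $b(F')$ exceptional fibers. Summing over the components proves the claim.

We now construct $G$. Suppose first that $\omega$ is nonzero on the regular fiber. Then $\mathcal O$ is small, and $A=\partial M$ because every boundary torus contains a fiber. Let $V$ be a fibered neighborhood of the exceptional fibers and of one regular fiber. Its complement is a circle bundle over a surface $R$ with nonempty boundary and of size $O(m)$, so it has a section. The class of this section differs from $f_*[F]$ by a class having intersection number zero with the fiber. Such a class is a sum of vertical annuli over arcs which cut $R$ into a disk. Each of these annuli can be added by twisting the section once around the fiber across the corresponding arc. The resulting section is $G$.

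Suppose next that $\omega$ vanishes on the regular fiber. Let $V$ be a fibered neighborhood of the $O(m)$ exceptional fibers on which $\omega$ is nonzero, and let $R$ be the underlying surface of the base of $M\backslash\operatorname{int}V$. As $\omega$ vanishes on every remaining fiber, it is pulled back from a relative class on $R$. That class is dual to an embedded 1-manifold $\Gamma\subset R$ which misses the cone points, and whose endpoints lie on the circles under $\partial V\cup A$. By joining adjacent endpoints, we may assume that each circle contains at most one. By band summing closed components to their neighbors, we may assume that $\Gamma$ has at most one closed component. Its preimage $G$ then consists of $O(m)$ annuli and at most one torus or Klein bottle.
\end{proof}

\subsection{Hyperbolic pieces}
Fix $\epsilon<1$ such that $2\epsilon$ is less than the Margulis constant. Let $M$ be a complete hyperbolic 3-manifold of finite volume. Its \emph{thin part} is the set of points lying on a homotopically nontrivial loop of length less than $\epsilon$, and its \emph{thick part} $M_0$ is the complement. The components of the thin part are tubes and cusps, and their lifts to $\mathbb H^3$ are convex. Their open $\epsilon/2$-neighborhoods lie in distinct components of the $2\epsilon$-thin part, so they are again disjoint embedded tubes and cusps. Let $M_0^+$ be the closed $\epsilon/4$-neighborhood of $M_0$.

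A class $\omega\in H^1(M)$ determines a double cover of $M$. An embedded surface is dual to $\omega$ exactly when this cover has a section over the complement which changes sheets across the surface. We shall build surfaces by choosing such sections one cell at a time. Areas of maps are counted with multiplicity.

\begin{lem}
\label{lem:voronoi}
Let $\omega\in H^1(M)$.
\begin{enumerate}
\item The class $\omega|_{M_0}$ is dual to a properly embedded surface $G_0\subset M_0$ with $|G_0|+\operatorname{length}(\partial G_0)=O(\vol M)$.
\item Let $X$ be the image of a Lipschitz map of area $a$ from a compact surface, and suppose that the double cover has a continuous section $\tau$ over $M_0^+\backslash X$. Then $G_0$ can be chosen with $|G_0|+\operatorname{length}(\partial G_0)=O(a)$, together with a section $\sigma$ over $M_0\backslash G_0$ which changes sheets across $G_0$. If $X$ has distance at least $\epsilon/4$ from a component $T$ of $\partial M_0$, then $G_0$ misses $T$ and $\sigma=\tau$ on $T$.
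\end{enumerate}
\end{lem}

\begin{proof}
Put $\delta=\epsilon/100$. Choose a maximal $\delta$-separated subset of $M_0^+$, and perturb it slightly so that its Voronoi decomposition is generic and transverse to $\partial M_0$. We consider only the cells which meet $M_0$. The cell with center $x$ is a convex polyhedron inside $B(x,2\delta)$, and it has $O(1)$ faces. The ball $B_x=B(x,10\delta)$ is embedded and lies in $M_0^+$. Each point lies in $O(1)$ of these balls, and there are $O(\vol M)$ cells.

Choose a section $\sigma_x$ over each $B_x$. Call a face which meets $M_0$ \emph{marked} if the sections belonging to its two cells disagree on it. Three cells meet along each edge and four at each vertex, so the marked faces intersect $M_0$ in a properly embedded surface $G_0$. The $\sigma_x$ fit together to give a section $\sigma$ which changes sheets exactly across $G_0$.

A face is a convex polygon with $O(1)$ sides and diameter at most $4\delta$. When lifted to $\mathbb H^3$ it meets at most one component of the lifted thin part, and it does so in a convex set. Hence each marked face contributes $O(1)$ cells to $G_0$ and length $O(1)$ to $\partial G_0$. This proves (1), with any choice of the $\sigma_x$.

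For (2), choose $\sigma_x$ to agree with $\tau$ on at least half of the volume of $B(x,\delta)$. Suppose that the face between the cells of $x$ and $y$ is marked. Then $\tau=\sigma_x$ on half of $B(x,\delta)$, and $\tau\neq\sigma_x$ on half of $B(y,\delta)\subset B_x$. Thus $B_x\backslash X$ is a union of two disjoint open sets whose volumes are bounded below. By the relative isoperimetric inequality, the area of $X\cap B_x$ is bounded below by a universal positive constant. There are therefore $O(a)$ marked faces. For the last assertion, if the cell of $x$ meets $T$ then $B_x$ misses $X$, and so $\sigma_x=\tau$.
\end{proof}

A section defined on the boundary of a tube extends over the tube. We may therefore put back into $M_0$ all tubes which $G_0$ does not meet, and $G_0$ remains dual to $\omega$. At most $|G_0|$ tubes are left out.

\begin{proof}[Proof of Proposition~\ref{prop:piece} when $M$ is hyperbolic]
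We work with the complete metric, and identify the cusps with collars of the boundary tori. Push $f(\partial F)$ to depth greater than 1 in the cusps. Triangulate $F$ with $O(m)$ triangles and straighten each one geodesically \cite[Chapter 6]{Thurston}. Since horoballs are convex, $\partial F$ stays at depth greater than 1. A geodesic triangle has area at most $\pi$, so after smoothing we may assume that $f$ is a smooth map of area $O(m)$.

We next move $f$ out of all but $O(m)$ cusps. The \emph{shell} of a cusp $P$ is the set of points whose distance from $P$ lies strictly between $\epsilon/4$ and $\epsilon/2$. Let $a_P$ be the area of $f$ in this shell. For all but $O(m)$ cusps, $P$ misses $f(\partial F)$ and $a_P<\epsilon^2/4$. For such a cusp, the coarea formula gives a horospherical torus $T$ in the shell, transverse to $f$, such that the curves of $f^{-1}(T)$ have images of total length at most $4a_P/\epsilon<\epsilon$. These curves are therefore null-homotopic in $T$, and they bound singular disks there of total area at most $(4a_P/\epsilon)^2\leq4a_P$. Surger $F$ along them using these disks. This splits off a closed surface $F_P$ which maps to the cusp bounded by $T$.

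If $F_P$ is homologically nontrivial in that cusp, then it maps to $T$ with odd degree, so $b(F_P)\geq2$. Since $\sum_P b(F_P)\leq m$, this happens for at most $m/2$ cusps. Call a cusp \emph{inactive} if $F_P$ is defined and is null-homologous in the cusp, and \emph{active} otherwise. There are $O(m)$ active cusps, and we let $A$ consist of their boundary tori. Delete all the $F_P$. The remaining map represents the same class in $H_2(M,A)$ and has area $O(m)$. Its image $X$ has distance at least $\epsilon/4$ from every inactive cusp.

The dual class $\omega\in H^1(M,\partial M\backslash A)$ is a double cover together with a section over the inactive cusps. Let $A'$ be the part of the active cusps at depth at least 1. Then $\omega$ vanishes on every loop which misses $X\cup A'$, and on every such arc with endpoints in the inactive cusps. Hence the given section extends to a continuous section $\tau$ over $M\backslash(X\cup A')$.

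Apply Lemma~\ref{lem:voronoi}(2), let $V$ be the union of the tubes met by $G_0$, and extend $G_0$ vertically through the active cusps. The resulting surface $G$ misses the inactive cusps, and $\sigma$ agrees with the given section there. So $G$ is dual to the restriction of the relative class $\omega$, as required.
\end{proof}

\section{Desingularizing surfaces in general 3-manifolds}
\label{sec:general}

Let $Y$ be a closed connected irreducible 3-manifold or the exterior of a nontrivial knot. By geometrization, there is a minimal family $\mathcal T$ of disjoint incompressible tori cutting $Y$ into Seifert fibered and hyperbolic pieces; see \cite[Chapter 1]{AFW}. By minimality, Seifert fibrations on the two sides of a torus of $\mathcal T$ never have the same fiber slope. We call $Y$ \emph{exceptional} if it is a torus bundle, or a union of two twisted $I$-bundles over the Klein bottle.

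\begin{lem}
\label{lem:jsj}
Suppose that $Y$ is not exceptional, and that $\alpha\neq0$ is represented by a singular surface with at most one boundary curve and with $b\leq g$. Then $\alpha$ is represented by a singular surface $f:F\to Y$, transverse to $\mathcal T$, such that the surface obtained by cutting $F$ along $f^{-1}(\mathcal T)$ has size $O(g)$.
\end{lem}

\begin{proof}
Among the representatives transverse to $\mathcal T$, with at most one boundary curve and with $b(F)\leq g$, choose one for which $f^{-1}(\mathcal T)$ has fewest curves. Since $\pi_2(Y)=0$ we may discard sphere components, and since $\partial Y$ is incompressible no component is a disk. Thus $F$ has at most $g$ components. No curve of $f^{-1}(\mathcal T)$ is null-homotopic in $\mathcal T$, as otherwise we could remove it by surgery. In particular, none of the regions into which these curves cut $F$ is a disk.

Consider the regions which are closed, are M\"obius bands, have negative Euler characteristic, or meet $\partial F$. There are $O(g)$ of each kind, and their total size is $O(g)$. Every other region is an annulus with both ends on $\mathcal T$. It suffices to show that there is no chain of four such annuli glued end to end, where we allow a chain to run more than once around a component of $F$.

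No such annulus is homotopic rel boundary into the boundary of its piece $M$, as otherwise we could remove two curves. So its core stabilizes two distinct boundary components of the universal cover of $M$. This is impossible if $M$ is hyperbolic. If $M$ is Seifert fibered over a hyperbolic orbifold, it forces both ends of the annulus to be powers of the fiber. The only other possibility is that $M$ is a twisted $I$-bundle over the Klein bottle. In that case the slopes of the two ends are exchanged by the covering involution $\iota$ of $\partial M$, and the only slopes fixed by $\iota$ are the fibers of the two Seifert fibrations of $M$.

Two consecutive annuli cannot both lie over hyperbolic orbifolds, since the fibers would then match. They cannot both lie in twisted $I$-bundles, since $Y$ is not exceptional. So the two types alternate, and a chain of four contains an annulus in a twisted $I$-bundle with a neighbor at each end. The fiber slope of the adjacent piece is then fixed by $\iota$. Again the fibers match, which is a contradiction.
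\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $Y$ is irreducible or a knot exterior, and that $\alpha\neq 0$ is represented by a surface with $b=g$. Then $g\geq1$. If $Y$ is exceptional, let $U$ be a neighborhood of a torus which cuts it into $T^2\times I$ or into two twisted $I$-bundles. These manifolds carry only finitely many homology classes, so $\alpha$ has an embedded representative of size $O(1)$ outside $U$, and Lemma~\ref{lem:complete} applies.

Otherwise, choose $f$ as in Lemma~\ref{lem:jsj}. Apply Proposition~\ref{prop:piece} to the part of $f$ in each piece $M$ which it meets, obtaining $V_M$, $A_M$ and $G_M$. Let $U$ consist of all the $V_M$, together with thin neighborhoods of those tori of $\mathcal T$ which belong to some $A_M$. Then $U$ has $O(g)$ components. The union of the $G_M$ gives a properly embedded surface of size $O(g)$ outside $U$, which represents the image of $\alpha$ in $H_2(Y,U\cup\partial Y)$. Lemma~\ref{lem:complete} now proves (2), and proves (1) for irreducible manifolds.

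In general, let $Y$ be a connected sum of prime manifolds $Y_i$. Make the map transverse to the decomposing spheres, and surger $F$ along all curves in their preimage. This writes $\alpha$ as a sum of classes represented by closed singular surfaces $F_i\to Y_i$, with $\sum b(F_i)\leq b(F)$. If $Y_i=S^2\times S^1$, the class is zero or is represented by an embedded sphere. In the other summands we use the irreducible case. Forming the connected sum away from the resulting toral surfaces and their submanifolds $U$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slice}]
Let $K_n$ be the connected sum of $2n$ figure-eight knots, which is slice. The family $\mathcal T$ for $E(K_n)$ consists of $2n$ tori, each of which contains a meridian of $K_n$. A surface representing the nonzero class has odd intersection number with the meridian, so it meets all of these tori. Lemma~\ref{lem:jsj} then gives $2n=O(\gamma_I(K_n))$.
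\end{proof}

\section{Representing $\mathbb{Z}_2$-homology classes in hyperbolic 3-manifolds}
\label{sec:hyperbolic}

We now set $\ell_0=(\epsilon/16)^2$, and call a closed geodesic \emph{short} if its length is less than $\ell_0$. A tube is \emph{odd} if the class $\omega$ dual to $\alpha$ is nonzero on its core. A surface representing $\alpha$ meets the boundary of an odd tube in an odd number of parallel essential curves, with even winding number, and possibly in some inessential ones. Our first lemma says that the cost of filling in such a curve is nearly independent of which curve it is.

\begin{lem}
\label{lem:tube}
Let $V$ be a tube of the thin part whose core $c$ has length $\ell$. Let $s$ be a slope on $\partial V$ with even winding number, and with length $L$. Then $N(s)=O(L/\sqrt\ell)$. If $c$ is short, then $|N(s)-N(c)|=O(L)$.
\end{lem}

\begin{proof}
Let $r$ be the radius of $V$, and let $z=\ell+i\theta$ be the complex length of $c$. The class $(p,q)\in H_1(\partial V;\Z)$ corresponds to the vector $w=pz+2\pi iq$ in a lattice $\Lambda\subset\mathbb C$ of covolume $2\pi\ell$. Its length $L(w)$ on $\partial V$ satisfies
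\[
|w|\sinh r\leq L(w)\leq|w|\cosh r\qquad\text{and}\qquad L(w)\geq|p|\,\ell\cosh r.
\]
By Dirichlet's approximation theorem, there is a vector with $1\leq p\leq\ell^{-1/2}$ and $|p\theta+2\pi q|\leq2\pi\sqrt\ell$. It has $|w|\leq8\sqrt\ell$. It also represents a homotopically nontrivial loop in the thick part, so $\cosh r\geq\epsilon/(8\sqrt\ell)$. Hence the winding number of $s$ is at most $8L/(\epsilon\sqrt\ell)$, and the first claim follows from \eqref{eq:N}.

If $c$ is short then $\cosh r\geq2$. Thus every essential curve on $\partial V$, including the meridian, has length at least $\epsilon$. Let $u,v$ be a reduced basis of $\Lambda$, so that $|u|\leq|v|$ and $|u||v|\leq\frac{2}{\sqrt3}\cdot2\pi\ell$. We have $|u|\geq\epsilon/\cosh r$. Each nonzero class in $\Lambda/2\Lambda$ contains $u$, $v$ or $u+v$, so the vector $w_0$ which defines $N(c)$ satisfies $|w_0|\leq2|v|$. If $w$ is the vector of $s$, then
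\[
\Delta(s,w_0)\leq\frac{|w||w_0|}{2\pi\ell}\leq\frac{4}{\sqrt3}\,\frac{|w|}{|u|}\leq\frac{4}{\sqrt3}\,\frac{L\coth r}{\epsilon}=O(L).
\]
The second claim follows from \eqref{eq:N}.
\end{proof}

To show that an embedded surface cannot avoid these costs, we need to bound its area while keeping it embedded. We use the following form of a theorem of Meeks, Simon and Yau, which allows one-sided surfaces.

\begin{thm}[\cite{MSY}, Theorem 1 and Remark 3.27]
\label{thm:msy}
Let $F$ be a closed embedded surface, nontrivial in $\Z_2$-homology, in a closed Riemannian 3-manifold. There are disjoint closed embedded minimal surfaces $\Sigma_j$ with the following property. After finitely many surgeries along embedded disks, an isotopy, and the removal of null-homologous components, $F$ consists of boundaries of tubular neighborhoods of the $\Sigma_j$, together with some of the $\Sigma_j$ themselves.
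\end{thm}

The union $\Sigma$ of those $\Sigma_j$ which occur themselves is then an embedded minimal surface homologous to $F$, with $b(\Sigma)\leq b(F)$.

\begin{lem}
\label{lem:lower}
In the setting of Theorem~\ref{thm:formula} we have $\BW(\alpha)=O(h(\alpha))$ and $\BW(K)=O(\gamma_3(K))$.
\end{lem}

\begin{proof}
In the closed case, apply Theorem~\ref{thm:msy} to an embedded surface realizing $g=h(\alpha)$. For a knot, truncate the complement deep in its cusp. Change the cusp metric $dt^2+e^{-2t}g_T$ near the boundary to $dt^2+\phi(t)^2g_T$, where $\phi$ is positive, convex and eventually constant. The double is then a closed nonpositively curved manifold. We apply Theorem~\ref{thm:msy} to the double of a spanning surface realizing $g=\gamma_3(K)$, and work in one of the two halves.

In both cases we obtain an embedded minimal surface $\Sigma$ with $b(\Sigma)\leq2g$, whose dual class restricts to $\omega$. By the Gauss equation, the curvature of $\Sigma$ is nonpositive everywhere, and is at most $-1$ where the ambient metric is hyperbolic. By the Gauss--Bonnet theorem, its area in the hyperbolic region is at most $-2\pi\chi(\Sigma)\leq4\pi g$.

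Let $V$ be an odd tube with short core $c$. Let $a_V$ be the area of the part of $\Sigma$ outside $V$ and within distance $\epsilon/2$ of it. By the coarea formula, this region contains a torus $T$ equidistant from $c$ and transverse to $\Sigma$, such that $\Sigma\cap T$ has length at most $2a_V/\epsilon$. The essential curves of $\Sigma\cap T$ have a common slope $s$, and their number $n$ is odd. Projection from $T$ to $\partial V$ does not increase length. So $s$ has length $O(a_V)$ on $\partial V$, and $n=O(a_V)$.

Let $\Sigma_V$ be the closed surface obtained by abstractly capping off the part of $\Sigma$ inside $T$. Tidying that part, and discarding closed components, gives a surface in a solid torus with boundary $s$. Each of the $(n-1)/2$ annuli adds at most 2 to $b$, so $N(s)\leq b(\Sigma_V)+n$. By Lemma~\ref{lem:tube},
\[
N(c)\leq b(\Sigma_V)+O(a_V).
\]
The regions belonging to different tubes are disjoint, so $\sum b(\Sigma_V)\leq b(\Sigma)\leq 2g$ and $\sum a_V\leq4\pi g$. Summing over $V$ proves the lemma.
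\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula} and Corollary~\ref{cor:systole}]
Consider first the closed case. Straightening a triangulated surface gives $\area(\alpha)=O(h_I(\alpha))$. Conversely, let $X$ be the image of a smooth map of area $a$ representing $\alpha$. Then $\omega$ vanishes on every loop which misses $X$, so the double cover has a section over $Y\backslash X$. Lemma~\ref{lem:voronoi}(2) gives a surface $G_0$ with
\[
|G_0|+\operatorname{length}(\partial G_0)=O(a).
\]
Applying Lemma~\ref{lem:complete} to $G_0$ and the tubes which it meets, we find that $h_I(\alpha)=O(a)$. Thus $h_I(\alpha)\asymp\area(\alpha)$. Using Lemma~\ref{lem:voronoi}(1) instead gives $h_I(\alpha)=O(\vol Y)$.

Now take $a=O(h_I(\alpha))$, and tidy $G_0$. This leaves one curve $s_V$ on each odd tube $V$, and none on the other tubes. The total length of these curves is $O(h_I(\alpha))$. Filling them with embedded surfaces gives
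\[
h(\alpha)\leq O(h_I(\alpha))+\sum_V N(s_V).
\]
By Lemma~\ref{lem:tube}, the sum is $O(\ell^{-1/2}h_I(\alpha))$. It is also at most $\BW(\alpha)+O(h_I(\alpha))$, as we see by using the second estimate of that lemma for the short cores and the first for the others. Together with Lemma~\ref{lem:lower} and the inequality $h_I\leq h$, this proves the estimates in the closed case.

For a knot, straighten an immersed spanning surface realizing $\gamma_I(K)$ as in the proof of Proposition~\ref{prop:piece}. Lemma~\ref{lem:voronoi}(2) gives a surface $G_0$ whose size and boundary length are $O(\gamma_I(K))$. We tidy it and fill the tubes as before. There remains one curve $s$ on the cusp torus, of length $O(\gamma_I(K))$, whose intersection number with the meridian $\mu$ is odd. The meridian has length at most 6 by the theorem of Agol \cite{Agol} and Lackenby \cite{Lackenby}, and the torus has area at least $\frac{\sqrt3}{2}\epsilon^2$. Hence $\Delta(s,\mu)=O(\gamma_I(K))$. By Lemma~\ref{lem:slopes}(1), we can change $s$ to a longitude by adding $O(\gamma_I(K))$ crosscaps. Discarding closed components, and adding one more crosscap if necessary, gives an embedded nonorientable spanning surface. This proves both upper bounds for $\gamma_3(K)$. The lower bound follows from Lemma~\ref{lem:lower} and $\gamma_I\leq\gamma_3$, and the volume bound from Lemmas~\ref{lem:voronoi}(1) and~\ref{lem:complete}.

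It remains to show that the exponent is optimal. Let $Y_k$ be the result of $2k$-surgery on the figure-eight knot, and let $\alpha_k$ be its nonzero class. The Seifert longitude $\lambda$ is a $(2k,\pm1)$ curve on the surgery solid torus. A genus one Seifert surface and a standard M\"obius band therefore show that $h_I(\alpha_k)\leq3$. For large $k$ the manifold $Y_k$ is hyperbolic, and the core $c$ of the surgery is its shortest geodesic, with length $\ell\asymp k^{-2}$ \cite{Thurston,NZ}. The thick parts converge to that of the knot complement, so $\lambda$ has bounded length on the boundary of the tube around $c$. This tube is odd, and Lemma~\ref{lem:tube} gives $N(c)\geq N(2k,1)-O(1)=k-O(1)$. By Lemma~\ref{lem:lower}, $h(\alpha_k)$ is at least a positive constant times $\ell^{-1/2}$ for large $k$.
\end{proof}

When the injectivity radius is large, the stability inequality for minimal surfaces shows that little is lost by passing to embedded surfaces.

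\begin{prop}
\label{prop:explicit}
Let $Y$ be a closed hyperbolic 3-manifold of injectivity radius $r$. Every nonzero $\alpha\in H_2(Y)$ is represented by an embedded surface $\Sigma$, with all components of negative Euler characteristic, such that
\[
-\chi(\Sigma)\leq\tfrac13\left(7+\pi^2r^{-2}\right)\left(h_I(\alpha)-1\right).
\]
\end{prop}

\begin{proof}
Let $\Sigma$ minimize area among flat cycles modulo 2 representing $\alpha$. It is a smooth embedded minimal surface \cite{Federer}. A connected immersed surface realizing $h_I(\alpha)$ has a one-vertex triangulation with $2h_I(\alpha)-2$ triangles, so straightening gives $\area(\Sigma)\leq2\pi(h_I(\alpha)-1)$.

Let $u$ be the radial first Dirichlet eigenfunction of a ball of radius $r$ in $\mathbb H^3$, whose eigenvalue is $\nu=1+\pi^2/r^2$. For $y\in Y$ let $u_y$ be the corresponding function supported on $B(y,r)$. Inside this ball $\Sigma$ is two-sided, so if $\mathrm{II}$ is its second fundamental form then stability gives
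\[
\int_\Sigma(|\mathrm{II}|^2-2)\,u_y^2\leq\int_\Sigma|\nabla^\Sigma u_y|^2.
\]
Integrate over $y\in Y$. At each point of $\Sigma$, the tangential component accounts on average for two thirds of $|\nabla u_y|^2$. We obtain $\int_\Sigma|\mathrm{II}|^2\leq(2+\frac23\nu)\area(\Sigma)$. The curvature of $\Sigma$ is $-1-\frac12|\mathrm{II}|^2$, so every component has negative Euler characteristic, and $-2\pi\chi(\Sigma)\leq(2+\frac13\nu)\area(\Sigma)$.
\end{proof}

Our methods do not decide whether any loss is needed in this situation.

\begin{open}
Is there an $r>0$ such that $h(\alpha)=h_I(\alpha)$ for every class $\alpha$ in every closed hyperbolic 3-manifold of injectivity radius at least $r$?
\end{open}

\end{document}
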